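\documentclass[journal,twocolumn,letterpaper]{IEEEtran}
\usepackage{amssymb,amsmath}

\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\begin{document}

\title{Hidden Variables and the Complexity of\\ Iterative Erasure Decoding of MDS Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The stopping redundancy of an MDS code of constant rate is exponential in its length. This rules out small Tanner graphs for iterative erasure decoding, but it says nothing about graphs with hidden variables, which can describe Reed--Solomon codes in polynomial size.

We show that no small graph works. Consider any factor graph for an MDS code of length $n$ and constant rate, with arbitrary hidden variables and arbitrary, possibly nonlinear, local constraints. If iterative erasure decoding recovers even one erased symbol with constant probability, at any fixed erasure probability $p>0$, then the graph has size $\exp(n^{2/5-o(1)})$ or more. A corresponding bound holds for every code in terms of its dual distance. When the constraints are parity checks the bound is exponential, and for generic Reed--Solomon codes it matches the stopping redundancy up to a polynomial factor. The main tool is a theorem stating that bounded independence fools monotone circuits, in a one-sided sense, once a small fraction of the input is erased. It also gives a monotone function of $N$ variables, computable in polynomial time, whose monotone circuit size is at least $\exp(N^{2/5-o(1)})$.
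\end{abstract}

\section{Introduction}

A code can be described by many graphs, and the success of an iterative decoder depends on which one is used. Schwartz and Vardy \cite{SV} asked how many rows a parity-check matrix of an $[n,k,d]$ code $\C$ must have if iterative decoding on its Tanner graph is to correct every pattern of $d-1$ erasures. This number is the \emph{stopping redundancy} $\rho(\C)$. For a linear MDS code with $0<k<n-1$, their work and that of Han, Siegel and Roth \cite{HS,HSR} gives
\begin{equation}\label{eq:rho}
\frac{1}{k+1}\binom nk\le\rho(\C)\le\frac{1+\ln k}{k}\binom nk ,
\end{equation}
where the upper bound uses checks of weight $k+1$. The logarithm can be removed by inserting the Tur\'an systems of \cite{Pik,GKPW} into the recurrence of \cite{HSR}.

The lower bound in \eqref{eq:rho} concerns graphs in which every variable is a code symbol. Many successful iterative schemes, among them turbo and polar codes, rely on further variables that are never transmitted \cite{Wib,For}. Such \emph{hidden variables} have been proposed as a way to make classical codes, and Reed--Solomon codes in particular, suitable for iterative decoding \cite{YCF,Yed}. So \eqref{eq:rho} leaves the underlying question unanswered: is there \emph{any} small graph on which an MDS code can be decoded iteratively?

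We use the following model. Throughout, $\Sigma$ is an alphabet of size $q\ge2$.

\begin{definition}
A \emph{realization} of a code $\C\subseteq\Sigma^n$ consists of variables, each with a finite alphabet, and constraints, each given by a table of allowed tuples for some of the variables. Of the variables, $n$ are the code symbols and the others are \emph{hidden}. Every codeword must extend to an assignment that satisfies all constraints. The \emph{size} of the realization is the sum of the alphabet sizes plus the total number of entries in the tables.
\end{definition}

\begin{definition}
The \emph{iterative erasure decoder} keeps a set of candidate values for every variable. An unerased symbol starts with its received value, and every other variable starts with its whole alphabet. A candidate is deleted if some constraint on that variable has no allowed tuple that uses it and consists only of candidates. This is repeated until nothing changes. A symbol is \emph{recovered} if a single candidate remains.
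\end{definition}

On a Tanner graph this is the usual peeling decoder. On any linear realization it is what the sum-product algorithm does over the erasure channel. On a nonlinear realization it tracks the supports of the sum-product messages. A parity check of large degree $m$ can be replaced by a chain of checks of degree three, of total size $O(mq^2)$, without weakening the decoder.

The \emph{dual distance} $d^\perp$ of a code, linear or not, is the largest integer such that any $d^\perp-1$ symbols of a uniformly random codeword are independent and uniform. An MDS code with $q^k$ codewords has $d^\perp=k+1$.

In this paper we answer the question in the negative. Suppose that the decoder recovers at least one erased symbol with probability $1/2$ or more, on a channel with fixed erasure probability $p>0$. We show that the size $N$ of the realization then satisfies
\begin{equation}\label{eq:main}
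\ln N=\Omega\bigl((d^\perp)^{2/5}/\ln^{3/5}n\bigr).
\end{equation}
No assumption is made on the alphabets, the cycles of the graph, the schedule or the number of iterations. If all constraints are parity checks, the right-hand side improves to $\Omega(d^\perp)$.

The lower bounds that we know for graphs with hidden variables, such as \cite{HC,Kas}, depend on the graph being cycle-free or having limited connectivity. Such restrictions cannot simply be dropped, since every linear code has a realization of size polynomial in $n$ and $q$. A general bound has to use the decoder. Bessiere \emph{et al.} \cite{BKNW} observed that local propagation can be simulated by monotone circuits. Gwynne and Kullmann \cite{GK} deduced that some linear systems have no small representation on which propagation finds all implied values. There the hard task is to decide from the erasure pattern whether a symbol is determined. For an MDS code this is a threshold function, which is easy, so the hardness must come from the symbol values.

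Our proof follows Razborov's approximation method \cite{Raz}. The closest earlier applications are to polynomial interpolation and bounded independence \cite{And,AB,HR,CKR}. In those, the accepted inputs are sparser than the rejected ones by a factor that grows with $n$. Here the ratio of the densities is $1-p$, which may be arbitrarily close to one, and the usual approximators (narrow DNFs) are inadequate. We define the approximators by a minimum cut instead, and show that they are close to polynomials of low degree. The resulting Theorem~\ref{thm:mono} is a monotone counterpart of Braverman's theorem on circuits of bounded depth \cite{Bra}.

The paper is organized as follows. Section~\ref{sec:lin} treats parity checks with hidden variables. Section~\ref{sec:gen} proves \eqref{eq:main}. Section~\ref{sec:circ} gives the consequence for circuit complexity, and Section~\ref{sec:end} lists open questions. One analytic lemma is proved in the Appendix.

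\section{Lower Bounds for Tanner Graphs}\label{sec:lin}

Let $\C\subseteq\F_q^n$ be linear. An \emph{extended Tanner graph} for $\C$ is a realization whose variables range over $\F_q$ and whose constraints are homogeneous linear equations. Its \emph{edges} are the nonzero coefficients. Let $L_j$ be the largest number of vectors of weight at most $j$ in a coset of $\C^\perp$.

\begin{theorem}\label{thm:lin}
Let $1\le j\le d^\perp-2$. Suppose that the set $Y$ of unerased positions is random and contains any given $(j+1)$-set with probability at most $\pi$. On an extended Tanner graph with $E$ edges, the decoder recovers an erased symbol with probability at most $3EL_j^2\pi$.
\end{theorem}

\begin{IEEEproof}
Extend a basis of $\C$ to satisfying assignments, and then all of $\C$ by linearity. Each variable becomes a linear functional on $\C$, that is, a coset of $\C^\perp$. A check reads $\sum_{i=1}^m c_iV_i=0$. Put $A_i=\sum_{h\le i}c_hV_h$ and $B_i=\sum_{h\ge i}c_hV_h$, empty sums being zero. For every check and every $i$, list the three additions
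\[
A_{i-1}+c_iV_i,\qquad c_iV_i+B_{i+1},\qquad A_{i-1}+B_{i+1}.
\]
These $3E$ additions, with scalings, suffice to compute any variable of a check from the others.

Call a coset \emph{light} if it contains a vector of weight at most $j$ supported in $Y$. Call a listed addition \emph{critical} if its summands are light and its sum is not. In that case the summands contain vectors $u,u'$ of weight at most $j$ such that $u+u'$ has weight above $j$ and is supported in $Y$. There are at most $L_j^2$ possible pairs $(u,u')$, so a given addition is critical with probability at most $L_j^2\pi$.

Unerased symbols are light. If no addition is critical, then every recovered variable is light as well. But a light erased symbol would give a nonzero word of $\C^\perp$ of weight at most $j+1<d^\perp$.
\end{IEEEproof}

Taking $j=\lfloor(d^\perp-1)/2\rfloor$ gives $L_j=1$, and hence the following.

\begin{corollary}\label{cor:lin}
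If $d^\perp\ge3$ and symbols are erased independently with probability $p$, then an erased symbol is recovered with probability at most $3E(1-p)^{d^\perp/2}$.
\end{corollary}

For generic Reed--Solomon codes, hidden variables improve on \eqref{eq:rho} by at most a polynomial factor. Here ``generic'' means that the evaluation points avoid the zeros of a certain nonzero polynomial, which is possible over every large enough field.

\begin{corollary}
Let $\C$ be a generic $[n,k]$ Reed--Solomon code with $2\le k<n-1$. The least number $E$ of edges in an extended Tanner graph that corrects every pattern of $n-k$ erasures satisfies
\[
\frac{1}{3k^2}\binom nk\le E\le2(1+\ln k)\binom nk .
\]
\end{corollary}

\begin{IEEEproof}
The upper bound comes from \eqref{eq:rho}. For the lower bound we use a theorem of Brakensiek, Gopi and Makam \cite{BGM}: no coset of a generic Reed--Solomon code of redundancy $k$ contains $L+1$ distinct vectors of total weight at most $Lk$. Up to scaling of coordinates, $\C^\perp$ is such a code. Taking $L=k-1$ gives $L_{k-1}\le k-1$. Now apply Theorem~\ref{thm:lin} with $j=k-1$ and $Y$ a random $k$-set.
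\end{IEEEproof}

\section{Lower Bounds for Arbitrary Realizations}\label{sec:gen}

We first fix some notation. Let $\Omega=\Sigma\cup\{*\}$, where $*$ denotes an erasure. For $a,b\in\Omega^n$, write $a\le b$ if $b_i=a_i$ whenever $a_i\ne*$. A function $\Omega^n\to\{0,1\}$ is \emph{monotone} if it respects this order, and we identify it with the set on which it equals~$1$. A \emph{monotone circuit} has as inputs the constants and the indicators $[z_i=\sigma]$, $\sigma\in\Sigma$. Its gates are binary ANDs and ORs, and its size is their number.

A random word of $\Sigma^n$ is \emph{$t$-wise uniform} if any $t$ of its symbols are independent and uniform. We write $x^{(p)}$ for the result of erasing each symbol of $x$ independently with probability $p$. Put
\[
\Lambda(n,t,p)=\left(\frac{p^6t^2}{\ln^3(4n/p)}\right)^{1/5}.
\]
The letters $c,C,C_0,C_1$ and all $O$-terms in this section stand for absolute constants. In particular they do not depend on $q$.

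\subsection{From Decoders to Circuits}

\begin{theorem}\label{thm:mono}
Let $x$ and $y$ be $t$-wise uniform random words of $\Sigma^n$, where $1\le t\le n$, and let $0<p\le1/2$. Every monotone circuit $F$ of size $S$ satisfies
\[
\Pr[F(x^{(p)})=1]\le\Pr[F(y)=1]+C(S+1)e^{-c\Lambda(n,t,p)}.
\]
\end{theorem}

Some erasures are needed. When $p=0$, a monotone circuit of linear size separates the binary words of odd weight from those of even weight. Before proving Theorem~\ref{thm:mono} we deduce the main result.

\begin{theorem}\label{thm:main}
Let $\C\subseteq\Sigma^n$ have dual distance $d^\perp\ge3$. Send a uniformly random codeword over the erasure channel with erasure probability $0<p\le1/2$. On any realization of size $N$, the decoder recovers at least one erased symbol with probability at most
\[
CN^3e^{-c\Lambda(n,d^\perp,p)}.
\]
\end{theorem}

\begin{IEEEproof}
Fix a position $j$, assumed erased, and a value $\sigma'$. Let $F$ indicate that the decoder deletes $\sigma'$ from the candidates at $j$. It is a function of the other $n-1$ received symbols.

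As in \cite{BKNW}, $F$ has a monotone circuit of size $O(N^2)$. For each variable, each value and each round, use a gate saying that the value has been deleted by that round. In round zero this is an OR of inputs or a constant. (Values that some constraint on the variable never uses are deleted at once.) In a later round, a tuple is dead if one of its entries has been deleted. A value is deleted if it was deleted earlier, or if in some constraint all tuples using it are dead. Each later round takes $O(N)$ gates, and $N$ rounds suffice.

Let $\sigma\ne\sigma'$. Let $x$ and $y$ be random codewords conditioned on having $\sigma$ and $\sigma'$ at position $j$, respectively, with that position removed. Both are $(d^\perp-2)$-wise uniform. The decoder never deletes a value of a satisfying assignment that agrees with the received word, so $F(y)=0$ always. Theorem~\ref{thm:mono} now bounds the probability of recovering position $j$ when $\sigma$ was sent there. Average over $\sigma$ and sum over the $n\le N$ positions.
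\end{IEEEproof}

More erasures only make the recovery of a given position less likely, so the bound for $p=1/2$ also covers $p>1/2$.

\begin{corollary}
Fix $R,\delta>0$, and let $\C$ be an MDS code of length $n$ and rate at least $R$. Any realization on which the decoder corrects every pattern of at most $\delta n$ erasures has size $\exp(\Omega(n^{2/5}/\ln^{3/5}n))$. In particular, this holds for decoding up to the minimum distance when the rate is also bounded away from $1$.
\end{corollary}

\begin{IEEEproof}
Apply Theorem~\ref{thm:main} with $p=\min\{\delta,1\}/2$.
\end{IEEEproof}

Reed--Muller codes of constant rate have $d^\perp=n^{1/2-o(1)}$. They achieve the capacity of the erasure channel under maximum-likelihood decoding \cite{RM}. Nevertheless, iterative decoding at any fixed $p>0$ needs size at least $\exp(n^{1/5-o(1)})$, and at least $\exp(n^{1/2-o(1)})$ on extended Tanner graphs.

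The rest of the section proves Theorem~\ref{thm:mono}. Let $\mu_1$ and $\mu_2$ be the distributions of $u^{(p)}$ and $u^{(p/2)}$, where $u$ is uniform on $\Sigma^n$. Let $\nu$ be the following coupling of them. Draw $a$ from $\mu_1$, and form $b$ by filling each erased position independently, with probability $1/2$, with a uniform symbol. Equivalently, draw $b$ from $\mu_2$, and form $a$ by erasing each unerased position with probability
\[
\gamma=p/(2-p)\in[p/2,\,1/3].
\]
The support of $\nu$ consists of all pairs with $a\le b$.

\subsection{A Transport Inequality}

Write $D(\cdot\|\cdot)$ for relative entropy in nats. The next lemma says that two distributions which can be coupled with $a\le b$ in \emph{some} way can be so coupled in a way close to $\nu$. It is in the spirit of the Schr\"odinger problem \cite{Leo} and of the midpoint argument of \cite{OV}, and it plays the role of a removal lemma such as that of \cite{FR}.

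\begin{lemma}\label{lem:tr}
Suppose that $\alpha$ and $\beta$ are the marginals of a distribution on pairs $a\le b$. Then they are the marginals of such a distribution $\pi$ with
\[
D(\pi\|\nu)\le\frac{16}{p}\bigl(D(\alpha\|\mu_1)+D(\beta\|\mu_2)\bigr).
\]
\end{lemma}

\begin{IEEEproof}
Choose $\pi$ with these marginals so that $D^*=D(\pi\|\nu)$ is least. Given $a\le b$, form $z$ from $b$ by erasing, independently with probability $1/2$, each position where $a$ and $b$ differ. This extends $\pi$ and $\nu$ to triples $a\le z\le b$. Write $D_{az}$, $D_{z|a}$, and so on, for the divergences between the corresponding marginal or conditional distributions of the two extensions.

Under $\nu$, the words $a$ and $b$ are independent given $z$, because $z_i$ determines either $a_i$ or $b_i$. Modify the extension of $\pi$ by making $a$ and $b$ independent given $z$. The new pair $(a,b)$ has the same marginals and still satisfies $a\le b$. By minimality and data processing,
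\begin{equation}\label{eq:glue}
D^*\le D_{az}+D_{zb}-D_z\le D_a+D_b+D_{z|a}+D_{z|b}.
\end{equation}

We use a standard tensorization. Suppose that channels $W_i$ satisfy $D(\kappa W_i\|\lambda_iW_i)\le\theta D(\kappa\|\lambda_i)$ for all input distributions $\kappa$. Then the product channel satisfies the same inequality with respect to $\prod\lambda_i$. Indeed, expand the output divergence by the chain rule. By convexity, its $i$th term can only grow if we condition on the earlier inputs instead of the earlier outputs. It is then at most $\theta$ times the $i$th term for the inputs.

Given $a$, the word $z$ arises from $b$ by replacing each position erased in $a$ by $*$ with probability $1/2$. By convexity we may take $\theta=1/2$, so $D_{z|a}\le D_{b|a}/2\le D^*/2$.

Given $b$, each unerased position of $b$ is erased in $a$ with probability $\gamma$ under $\nu$, and an erasure survives in $z$ with probability $1/2$. Write $\mathrm d$ for binary divergence, and let $\phi(s)=\mathrm d(s\|\gamma)$ and $\psi(s)=\mathrm d(s/2\|\gamma/2)$. Both vanish to second order at $\gamma$, and
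\[
\phi''(v)=\frac1{v(1-v)},\qquad
\frac{\psi''(v)}{\phi''(v)}=\frac{1-v}{2-v}\le\frac12-\frac v4 .
\]
By Taylor's formula, $\psi(s)/\phi(s)\le1/2-\bar v/4$, where $\bar v$ is the mean of $v$ between $\gamma$ and $s$ under the weight $|s-v|\phi''(v)$. If $s>\gamma$ then $\bar v\ge\gamma$. If $s<\gamma$ then the weight $(1-s/v)/(1-v)$ increases with $v$, so $\bar v\ge\gamma/2$. Hence $D_{z|b}\le(1/2-\gamma/8)D^*$.

Substituting in \eqref{eq:glue} gives $\gamma D^*/8\le D_a+D_b$.
\end{IEEEproof}

\subsection{Robust Approximators}

Let $H$ be monotone and $\eta>0$. Call $a$ \emph{$\mu_1$-exceptional} if
\[
H(a)=0\quad\text{and}\quad\nu\bigl(H(b)=0\mid a\bigr)<\eta .
\]
Call $b$ \emph{$\mu_2$-exceptional} if
\[
H(b)=1\quad\text{and}\quad\nu\bigl(H(a)=1\mid b\bigr)<\eta .
\]
Thus a point is exceptional when its value is almost certain to be changed by the noise.

\begin{lemma}\label{lem:cut}
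Let $0<\xi\le\eps\le1/2$ and $\eta=\xi^{64/p}$. For every monotone $F$ there is a monotone $H$ with
\begin{equation}\label{eq:sand}
\mu_1(F\setminus H)+\mu_2(H\setminus F)\le\eps
\end{equation}
such that, for $i=1,2$, the $\mu_i$-exceptional points have $\mu_i$-measure less than $\xi$.
\end{lemma}

\begin{IEEEproof}
Choose a monotone $H$ that minimizes
\[
J(H)=\frac{\mu_1(F\setminus H)+\mu_2(H\setminus F)}{\eps}+\mu_2(H)-\mu_1(H).
\]
Since $J(H)\le J(F)\le1$ and $\mu_2(H)\ge\mu_1(H)$, we have \eqref{eq:sand}.

Let $A$ be the set of $\mu_1$-exceptional points, and suppose that $\mu_1(A)\ge\xi$. For $A'\subseteq A$, let $U(A')$ be the set of points outside $H$ that lie above some point of $A'$. Then $H\cup U(A')$ is monotone, and $A'\subseteq U(A')$. By minimality of $J(H)$,
\[
\mu_1(A')\le(1+1/\eps)\,\mu_2(U(A'))\le(2/\eps)\,\mu_2(U(A')).
\]
This is Hall's condition. By the max-flow min-cut theorem there is a distribution on pairs $a\le b$, with $a\in A$ and $b\notin H$, whose marginals satisfy
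\[
\alpha=\mu_1(\cdot\mid A),\qquad\beta\le\frac{2}{\eps\xi}\,\mu_2 .
\]
Therefore $D(\alpha\|\mu_1)+D(\beta\|\mu_2)\le4\ln(1/\xi)$. The distribution $\pi$ of Lemma~\ref{lem:tr} is supported on $A\times H^c$, so
\[
\nu(A\times H^c)\ge e^{-D(\pi\|\nu)}\ge\xi^{64/p}=\eta .
\]
This contradicts the definition of $A$.

For a set $B'$ of $\mu_2$-exceptional points, remove from $H$ the set $U'(B')$ of its points that lie below some point of $B'$. Minimality gives $\mu_2(B')\le(2/\eps)\mu_1(U'(B'))$, and the same argument applies with the two marginals exchanged.
\end{IEEEproof}

\subsection{Polynomial Approximation}

A real function on $\Omega^n$ has \emph{degree at most $w$} if it is a sum of functions that each depend on at most $w$ positions. Fix $\mu\in\{\mu_1,\mu_2\}$, and take all norms with respect to $\mu$. Let $\Ex_i$ average over position $i$, and put $L_i=I-\Ex_i$ and $L_R=\prod_{i\in R}L_i$. Every $f$ is the orthogonal sum of its components $f_S=L_S\prod_{i\notin S}\Ex_if$. Writing $W_k(f)=\sum_{|S|=k}\|f_S\|_2^2$, we have
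\begin{equation}\label{eq:mom}
\sum_k\binom k\ell W_k(f)=\sum_{|R|=\ell}\|L_Rf\|_2^2 .
\end{equation}

We need the robust sunflower lemma of Alweiss, Lovett, Wu and Zhang \cite{ALWZ}, in the form due to Rao \cite{Rao}; see also \cite{BCW}.

\begin{lemma}[\cite{ALWZ,Rao}]\label{lem:sun}
Let $j\ge1$ and $0<\delta,\eta\le1/2$. Let $\mathcal M$ be a family of at least $(C_0\delta^{-1}\ln(j/\eta))^j$ sets of size $j$. Then some proper subset $T$ of a member of $\mathcal M$ has the following property. If $X$ contains each point independently with probability $\delta$, then with probability greater than $1-\eta$ some $M\in\mathcal M$ satisfies $T\subseteq M\subseteq T\cup X$.
\end{lemma}

The counting in the next proof is modeled on the canonical decision tree in H{\aa}stad's switching lemma \cite{Has}.

\begin{lemma}\label{lem:mom}
Let $\ell\ge1$, and let $H$ be given by Lemma~\ref{lem:cut} with $\xi\le(p/4n)^\ell$. For $\mu=\mu_1$ and for $\mu=\mu_2$,
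\[
\sum_k\binom k\ell W_k(H)\le K^\ell,\qquad K=C_1p^{-1}\ln(\ell/\eta).
\]
\end{lemma}

\begin{IEEEproof}
Let $z^{E}$ be $z$ with the positions in $E$ erased, and put
\[
\partial_RH(z)=\sum_{E\subseteq R}(-1)^{|E|}H(z^{E}).
\]
Since $L_i$ annihilates functions that do not depend on position $i$, we have $L_RH=L_R\partial_RH$. Also $|\partial_RH|\le2^\ell$ for $|R|=\ell$. By \eqref{eq:mom}, it suffices to show that
\begin{equation}\label{eq:count}
\sum_{|R|=\ell}\mu\{z:\partial_RH(z)\ne0\}\le1+\left(\frac{8C_0}{p}\ln\frac\ell\eta\right)^\ell .
\end{equation}

If $\partial_RH(z)\ne0$, then no position of $R$ is erased in $z$. Call such a pair $(z,R)$ \emph{clean} if none of the points $z^E$, $E\subseteq R$, is $\mu$-exceptional. For fixed $E$, the words that are unerased on $E$ and have $z^E=z'$ have total measure at most $(2/p)^{|E|}\mu(z')$. So the pairs that are not clean contribute at most $n^\ell2^\ell(2/p)^\ell\xi\le1$ to \eqref{eq:count}.

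To count clean pairs, fix a \emph{base point}. A set of \emph{moves} will always consist of moves at distinct positions.
\begin{itemize}
\item If $\mu=\mu_2$, the base point is $z$, and a move erases a position. Let $G(E)$ be the value of $1-H$ after the moves in $E$, and put $\delta=\gamma$.
\item If $\mu=\mu_1$, the base point is $z^R$, and a move writes a symbol into an erased position. Let $G(E)$ be the value of $H$ after the moves in $E$, and put $\delta=1/(2q)$.
\end{itemize}
In both cases $G$ is increasing. Call $E$ \emph{regular} if it leads to a point that is not $\mu$-exceptional. A clean pair with the given base point corresponds to a set $Q$ of $\ell$ moves, all of whose subsets are regular, such that $\sum_{E\subseteq Q}(-1)^{|E|}G(E)\ne0$. We claim that there are at most $(4r)^\ell$ such sets, where $r=C_0\delta^{-1}\ln(\ell/\eta)$.

First fix $E$ with $G(E)=0$, and fix $1\le j\le\ell$. Let $\mathcal M$ consist of the $j$-sets $M$ of further moves that are minimal with $G(E\cup M)=1$ and have $E\cup T$ regular for all $T\subseteq M$. We show that $|\mathcal M|<r^j$. Otherwise take $T$ from Lemma~\ref{lem:sun}. By minimality $G(E\cup T)=0$, and $E\cup T$ is regular. We get a contradiction by showing that the noise of $\nu$, applied after $E\cup T$, makes $G$ equal to $1$ with probability greater than $1-\eta$.

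For $\mu=\mu_2$ this is immediate, as the noise makes each move independently with probability $\delta$. For $\mu=\mu_1$ the noise also makes each move with probability $\delta$, but the $q$ moves at one position exclude each other. This only helps. Pass from independent to exclusive moves one position at a time. Each $M$ has at most one move at that position. So, given the other positions, the event in Lemma~\ref{lem:sun} is either certain or says that one of some $h\ge0$ moves is made. Finally, $h\delta\ge1-(1-\delta)^h$.

Now we encode $Q$. We maintain sets $E\subseteq V\subseteq Q$, initially empty, such that
\[
\sum_{E'\subseteq Q\setminus V}(-1)^{|E'|}G(E\cup E')\ne0 .
\]
While $V\ne Q$, the function $E'\mapsto G(E\cup E')$ is not constant. Hence $G(E)=0$, and there is a minimal nonempty $M\subseteq Q\setminus V$ with $G(E\cup M)=1$. Split the sum according to $E'\cap M$, and choose a value $E''$ of this intersection whose part is nonzero. Replace $V$ by $V\cup M$ and $E$ by $E\cup E''$. The successive sets $M$ partition $Q$. There are at most $2^\ell$ choices for their sizes, at most $r^\ell$ for the sets themselves, and $2^\ell$ for the subsets $E''$. This proves the claim.

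For $\mu_2$, the clean pairs thus contribute at most $(4r)^\ell$, and $\delta^{-1}\le2/p$. For $\mu_1$ we have $\mu_1(z)\le(pq)^{-\ell}\mu_1(z^R)$, so they contribute at most $(4r/(pq))^\ell$, and $\delta^{-1}=2q$. In both cases \eqref{eq:count} follows.
\end{IEEEproof}

Lemma~\ref{lem:mom} gives good approximations in $L^2$, but we shall need them in $L^4$. Let $T_\tau$ be the operator that multiplies $f_S$ by $e^{-\tau|S|}$. For real $\tau\ge0$ it resamples each position with probability $1-e^{-\tau}$, so it contracts every $L^r$ norm. The following estimate is of the kind obtained on the discrete cube in \cite{MN,EI}. It is proved in the Appendix.

\begin{lemma}\label{lem:heat}
For every real function $g$, every $0<\tau\le1$ and every integer $w\ge1$, there is a function $P$ of degree at most $w$ with
\[
\|T_\tau g-P\|_4\le e^{-w(\tau/6)^{3/2}}\|g\|_4 .
\]
\end{lemma}

\begin{lemma}\label{lem:poly}
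Let $m\ge1$ and $K\ge1$. If a $\{0,1\}$-valued $H$ satisfies $\sum_k\binom k{2m}W_k(H)\le K^{2m}$, then $\|H-P\|_4\le2^{-m}$ for some $P$ of degree $O(mK^{3/2})$.
\end{lemma}

\begin{IEEEproof}
Consider the polynomial
\[
\Phi(s)=\sum_{i=0}^{m-1}\binom{2m-1}{i}(1-s)^is^{2m-1-i}.
\]
It is divisible by $s^m$, and the absolute values of its coefficients sum to at most $8^{m-1}$. For $0\le s\le1$, the quantity $1-\Phi(s)$ is a binomial tail probability and lies between $0$ and $(4(1-s))^m$.

Put $\tau=1/(2^{11}mK)$ and $h=H-\Phi(T_\tau)H$. Then $\|h\|_\infty\le8^m$. Since $k^{2m}\le(2m)^{2m}\max\{1,\binom k{2m}\}$,
\[
\|h\|_2^2\le\sum_k(4\tau k)^{2m}W_k(H)\le2(8m\tau K)^{2m}.
\]
Hence $\|h\|_4^4\le\|h\|_\infty^2\|h\|_2^2\le2^{1-10m}$, and so $\|h\|_4\le2^{-m-1}$.

Next, $\Phi(T_\tau)H=T_{m\tau}g$ for some $g$ with $\|g\|_4\le8^{m-1}$, and $m\tau=1/(2^{11}K)$. By Lemma~\ref{lem:heat}, this function is within $2^{-m-1}$ of a function of degree $O(mK^{3/2})$.
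\end{IEEEproof}

\subsection{Passing to Bounded Independence}

For a real function $P$, let $\widehat P$ be the indicator of $P\ge1/2$.

\begin{lemma}\label{lem:transfer}
Let $\D$ be a distribution on $\Omega^n$ that agrees with $\mu$ on every set of $t$ positions. For $i=1,2,3$, let $H_i$ be $\{0,1\}$-valued, and let $P_i$ have degree at most $t/4$, with $\|H_i-P_i\|_4\le\eps\le1$ under $\mu$. Then every $\Gamma:\{0,1\}^3\to\{0,1\}$ satisfies
\[
\Ex_\D\,\Gamma(\widehat P_1,\widehat P_2,\widehat P_3)=\Ex_\mu\,\Gamma(H_1,H_2,H_3)+O(\sqrt\eps).
\]
\end{lemma}

\begin{IEEEproof}
We have $P_i^2-P_i=(P_i-H_i)(P_i+H_i-1)$, so $\Ex_\mu(P_i^2-P_i)^2\le4\eps^2$ by Cauchy--Schwarz. This is the mean of a function of degree at most $t$, and so it is the same under $\D$. Since $|P_i-\widehat P_i|^2\le|P_i^2-P_i|$ pointwise, we get $\Ex_\D(P_i-\widehat P_i)^4\le4\eps^2$.

Extend $\Gamma$ to a multilinear polynomial. The function $\Gamma(P_1,P_2,P_3)$ has degree at most $t$, so it has the same mean under $\mu$ and $\D$. By H\"older's inequality, replacing each $P_i$ by $H_i$ changes the mean under $\mu$ by $O(\eps)$. Likewise, replacing each $P_i$ by $\widehat P_i$ changes the mean under $\D$ by $O(\sqrt\eps)$.
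\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:mono}]
Let $m=\lfloor c'\Lambda(n,t,p)\rfloor$ for a small absolute constant $c'>0$. We may assume that $m\ge1$, since otherwise the theorem is trivial for large $C$. Put
\[
\eps=2^{-m},\qquad\ell=2m,\qquad\xi=(p/4n)^{2m}.
\]
In Lemma~\ref{lem:mom} we then have $K=O(p^{-2}m\ln(4n/p))$. The degree in Lemma~\ref{lem:poly} is
\[
O\bigl(p^{-3}m^{5/2}\ln^{3/2}(4n/p)\bigr),
\]
which is at most $t/4$ if $c'$ is small.

We attach to every node $g$ of the circuit a monotone function $H_g$ and two functions $P_{g,1},P_{g,2}$ of degree at most $t/4$, with $\|H_g-P_{g,i}\|_4\le\eps$ under $\mu_i$. For an input, all three equal $g$. For a gate $g=g'\circ g''$, where $\circ$ is AND or OR, obtain $H_g$ by applying Lemma~\ref{lem:cut} to $H_{g'}\circ H_{g''}$. Then obtain $P_{g,1}$ and $P_{g,2}$ from Lemmas~\ref{lem:mom} and~\ref{lem:poly}. Each $H_g$ is exactly monotone, so the same parameters serve at every depth.

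Let $a=x^{(p)}$ and $b=y^{(p/2)}$. Their distributions agree with $\mu_1$ and $\mu_2$, respectively, on every $t$ positions. By \eqref{eq:sand} and Lemma~\ref{lem:transfer}, each of the events
\begin{align*}
\widehat P_{g,1}(a)&<\widehat P_{g',1}(a)\circ\widehat P_{g'',1}(a),\\
\widehat P_{g,2}(b)&>\widehat P_{g',2}(b)\circ\widehat P_{g'',2}(b)
\end{align*}
has probability $O(\sqrt\eps)$. If no event of the first kind occurs, then $g(a)\le\widehat P_{g,1}(a)$ for all $g$, by induction along the circuit. If none of the second kind occurs, then $\widehat P_{g,2}(b)\le g(b)$ for all $g$.

Let $H$ be the approximator at the output. Applying Lemma~\ref{lem:transfer} once more on each side gives
\begin{align*}
\Pr[F(a)=1]&\le\mu_1(H)+O((S+1)\sqrt\eps),\\
\mu_2(H)&\le\Pr[F(b)=1]+O((S+1)\sqrt\eps).
\end{align*}
Finally, $\mu_1(H)\le\mu_2(H)$ and $F(b)\le F(y)$ by monotonicity.
\end{IEEEproof}

\section{On Monotone Circuit Complexity}\label{sec:circ}

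Theorem~\ref{thm:mono} also gives a lower bound for an explicit total function. Let $n=2^m$ with $m\ge3$. Let $\mathcal B$ be the binary image of the $[n,n/2]$ Reed--Solomon code over $\F_n$. It has length $mn$ and minimum distance greater than $n/2$, and any $n/2$ bits of a random codeword are uniform.

Introduce $N=2(mn-1)$ Boolean variables $u_{i,\sigma}$, where $2\le i\le mn$ and $\sigma\in\{0,1\}$. Put $f(u)=1$ if and only if the linear system
\[
x\in\mathcal B,\qquad x_1=0,\qquad x_i=\sigma\ \text{ whenever }u_{i,\sigma}=1
\]
has no solution. The function $f$ is monotone, and Gaussian elimination computes it in polynomial time.

\begin{corollary}
Every monotone circuit for $f$ has size $\exp(\Omega(N^{2/5}/\ln^{11/5}N))$.
\end{corollary}

\begin{IEEEproof}
Put $u_{i,\sigma}=[z_i=\sigma]$. Let $x$ and $y$ be random codewords with first bit $1$ and $0$, respectively, and drop that bit. Both are $(n/2-1)$-wise uniform, and $f(y)=0$ always. Take $p=1/(8m)$. With probability at least $3/4$, fewer than $n/2$ bits of $x$ are erased. Then $f(x^{(p)})=1$, by the minimum distance of $\mathcal B$. Now apply Theorem~\ref{thm:mono}.
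\end{IEEEproof}

The best earlier exponent that we know of for a monotone function computable in polynomial time is $1/3-o(1)$, due to de Rezende and Vinyals \cite{dRV}. For a function in NP, the exponent $1/2-o(1)$ is known \cite{CKR}.

\section{Concluding Remarks}\label{sec:end}

Hidden variables, nonlinear constraints and unlimited iterations do not make MDS codes iteratively decodable on small graphs. More generally, a code that can be decoded at a fixed erasure probability on a graph of polynomial size must have polylogarithmic dual distance.

For extended Tanner graphs the bound is exponential, while for arbitrary realizations we have proved only a stretched exponential. Is the truth exponential there as well? A proof for binary codes with linear distance and dual distance, valid for all monotone circuits, would give a monotone circuit lower bound of the form $2^{\Omega(N)}$. A smaller step would be to replace $\tau^{3/2}$ by $\tau$ in Lemma~\ref{lem:heat}, in line with the heat-smoothing question of \cite{MN}. That would raise the exponent $2/5$ to $1/2$.

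Our bounds concern erasure decoding by deletion of candidates. They do not cover decoders that use real-valued messages on nonlinear graphs, or channels with errors. It would be interesting to know what can be said in those settings.

\appendix[Proof of Lemma~\ref{lem:heat}]

Put $\Delta=\sum_iL_i$, so that $T_\zeta=e^{-\zeta\Delta}$ is defined for complex $\zeta$. We first show that $T_\zeta$ contracts complex $L^4$ when $|\arg\zeta|\le\pi/3$. This is a case of a theorem of Liskevich and Perelmuter \cite{LP}, and the proof is short.

For $h=T_{se^{\mathrm i\varphi}}g$ we have
\[
\frac{d}{ds}\|h\|_4^4=-4\,\mathrm{Re}\Bigl(e^{\mathrm i\varphi}\sum_i\Ex\bigl[(L_ih)\,\bar h|h|^2\bigr]\Bigr).
\]
Let $X$ and $Y$ be the values of $h$ before and after position $i$ is resampled. Put $v=X-Y$ and $Z_r=Y+rv$. The $i$th expectation equals
\begin{multline*}
\tfrac12\Ex\Bigl[v\,\bigl(\bar X|X|^2-\bar Y|Y|^2\bigr)\Bigr]\\
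=\tfrac12\Ex\int_0^1\bigl(2|Z_r|^2|v|^2+\bar Z_r^2v^2\bigr)\,dr .
\end{multline*}
The integrand lies in the convex cone $|\arg|\le\arcsin(1/2)=\pi/6$. Hence the derivative is nonpositive when $|\varphi|\le\pi/3$.

By duality, the $L^4$ distance from $T_\tau g$ to the functions of degree at most $w$ equals $\Ex[\psi\,T_\tau g]$ for some $\psi$ that is orthogonal to them and has $\|\psi\|_{4/3}\le1$. Put $U(\zeta)=\Ex[\psi\,T_\zeta g]$ and $M=\|g\|_4$. Then $U$ is a polynomial in $e^{-\zeta}$ that is divisible by $e^{-w\zeta}$, and $|U|\le M$ in the sector $|\arg\zeta|\le\pi/3$.

Since $2\sqrt3>\pi$, the sector contains a full period of $U$ on the line $\mathrm{Re}\,\zeta=2$. The maximum principle in the variable $e^{-\zeta}$ therefore gives
\[
|U(\zeta)|\le Me^{-w(\mathrm{Re}\,\zeta-2)}\qquad\text{for }\mathrm{Re}\,\zeta\ge2 .
\]
Now consider $U(\zeta)\exp(w(\zeta/6)^{3/2})$ on the part of the sector where $|\zeta|\le6$. On the two straight sides the exponential has modulus $1$. On the arc it has modulus at most $e^w$, while $\mathrm{Re}\,\zeta\ge3$ gives $|U|\le Me^{-w}$. So the product is bounded by $M$ on the boundary, and hence inside. Taking $\zeta=\tau$ proves the lemma.

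\end{document}
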